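\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb, amsthm, amsmath}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{ques}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Der}{Der}
\newcommand{\id}{\mathrm{id}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}

\title[Uniqueness of Embeddings of $\C^3$ into $\C^6$]
{Uniqueness of Embeddings of Affine Three-Space into Affine Six-Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

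\begin{abstract}
We prove that any two closed embeddings of $\C^3$ into $\C^6$ differ by a
polynomial automorphism of $\C^6$. The main step is to show that every family
of embeddings of $\C^2$ into $\C^5$ parametrized by the affine line is trivial.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, an \emph{embedding} is a closed algebraic embedding. Two embeddings
$f, g \colon X \to \C^n$ are called \emph{equivalent} if $g = \Phi \circ f$ for
some polynomial automorphism $\Phi$ of $\C^n$. An embedding of $\C^d$ is
\emph{rectifiable} if it is equivalent to $x \mapsto (x,0)$. The embedding
problem asks for which pairs $(d,n)$ all embeddings $\C^d \to \C^n$ are
rectifiable; see \cite{Kra96}. The purpose of this paper is to settle the pair
$(3,6)$.

\begin{theorem}\label{thm.main}
Every embedding of $\C^3$ into $\C^6$ is rectifiable. The same holds for
embeddings of $\C^3$ into $\C^n$ for all $n \geq 6$.
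\end{theorem}

In particular, the ideal of a closed subvariety of $\C^6$ that is isomorphic to
$\C^3$ is generated by three polynomials, and these can be chosen to be part of
a coordinate system.

We describe how Theorem~\ref{thm.main} relates to earlier work. Embeddings of
the line into the plane are rectifiable by the theorem of Abhyankar, Moh and
Suzuki \cite{AM75, Suz74}. Following work of Jelonek \cite{Jel87}, it was shown
by Kaliman \cite{Kal91} and by Nori and Srinivas \cite{Sri91} that all
embeddings of a smooth affine variety of dimension $d$ into $\C^n$ are
equivalent once $n \geq 2d+2$. For $\C^3$ this requires $n \geq 8$. Feller and
van Santen \cite{FvS19} extended the case of the line to all connected affine
algebraic groups, apart from products of a torus with $\C^3$, $\mathrm{SL}_2$
or $\mathrm{PSL}_2$. The proofs in \cite{Kal91, Sri91, FvS19} rest on finding
projections that restrict to embeddings. For $n \leq 2d+1$, one has to expect
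that a generic projection has double points.

The bound $2d+2$ cannot be lowered for arbitrary varieties. Fedorov
\cite{Fed26} constructed non-equivalent embeddings into $\C^{2d+1}$ of every
smooth affine variety $X$ of dimension $d$ with
$\mathrm{CH}_0(X) \otimes \mathbb{Q} \neq 0$, although such embeddings are
always holomorphically equivalent \cite{Kal92}. Some bound is needed for $\C^3$
as well, since there is a non-rectifiable embedding of $\C^3$ into $\C^4$
\cite{Ope26}. For recent work on the pair $(1,3)$, which we do not treat, see
\cite{FD26, WW26}.

The pair $(3,6)$ has a special position in topology. Haefliger's method of
removing double points shows that smooth $d$-spheres in $S^n$ are unknotted if
$2n > 3(d+1)$ \cite{Hae61}. In codimension at least three this inequality first
fails at $(3,6)$, and there are smoothly knotted three-spheres in $S^6$
\cite{Hae62}. In contrast, piecewise linear spheres and locally flat
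topological spheres of codimension at least three are unknotted
\cite{Zee63, Sta63}. Theorem~\ref{thm.main} says that, in the first dimension
where these categories differ, complex algebraic embeddings behave like the
latter two.

We deduce Theorem~\ref{thm.main} from the following statement about families.

\begin{theorem}\label{thm.family}
Let $n \geq 5$ and let
\[
	\C \times \C^2 \to \C \times \C^n \, , \quad (a,x) \mapsto (a, f(a,x))
\]
be an embedding. Then there is an automorphism of $\C \times \C^n$ that
preserves the first coordinate and sends $(a,f(a,x))$ to $(a,x,0)$ for all $a$
and $x$.
\end{theorem}

It is not hard to rectify each member of such a family. The content of
Theorem~\ref{thm.family} is that the rectifying automorphisms can be chosen
without poles in $a$. The difficulty comes from double points of projections
that escape to infinity as $a$ approaches a special value.

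The comparison with topology suggests the following question.

\begin{ques}\label{qu.codim3}
Is every embedding of $\C^d$ into $\C^{d+3}$ rectifiable?
\end{ques}

We obtain a positive answer only for $d \leq 3$. Both halves of our argument
use that the double point loci involved have dimension at most one, and we do
not settle Question~\ref{qu.codim3} for any $d \geq 4$.

\subsection{Tools for the proof of Theorem~\ref{thm.main}}

Section~\ref{sec.notions} sets up embeddings over a base ring and provides our
two ways of producing automorphisms. The first is the shear that underlies
\cite{Kal91, Sri91}; see Lemma~\ref{lem.shear}. The second is a version of
Quillen's patching argument \cite{Qui76, BCW77}; see
Proposition~\ref{prop.patching}.

\begin{quote}
\textbf{Patching-tool.}
Let $R$ be a domain over which finitely generated projective modules are free.
An embedding $\A^d_R \to \A^n_R$ that is rectifiable over every local ring of
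$R$ is rectifiable over $R$.
\end{quote}

Section~\ref{sec.genproj} contains the generic projection results. Our
projections are not embeddings, so the task is to describe which functions
descend along them. We show that a function descends as soon as it vanishes on
the double point locus.

\subsection{Outline of the proof of Theorem~\ref{thm.main}}

We straighten one coordinate at a time. If a component of an embedding
$\A^d \to \A^n$ is a coordinate $t$ of the source, then the other components
form a family of embeddings $\A^{d-1} \to \A^{n-1}$ with parameter $t$. The
codimension stays the same, the fibers become smaller, and the patching-tool
lets us work locally in the parameters.

In Section~\ref{sec.lines} we treat one-parameter families of lines in $\A^4$
and single planes in $\C^5$. In Section~\ref{sec.reduction} we straighten one
coordinate of an embedding $\C^3 \to \C^6$. For this we combine a projection of
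the target with a projection of the source. This reduces
Theorem~\ref{thm.main} to Theorem~\ref{thm.family}.

Section~\ref{sec.families} contains the proof of Theorem~\ref{thm.family}.
Straightening a second coordinate $t$ yields a family of lines with two
parameters $a$ and $t$. A projection of this family to $\A^3$ has double points
over a curve in the parameter plane, and a dimension count does not allow us to
move this curve off a given point. We choose $t$ so that the curve misses the
whole line $a = 0$. This is done in three steps.
\begin{itemize}
	\item We rectify the fiber over $a = 0$. Then all double points lie outside
	the unit ball for the $a$-adic absolute value.
	\item We add to $t$ a polynomial with transcendental coefficients, in such a
	way that $t$ can still be made a component of the embedding.
	\item We differentiate with respect to these coefficients. If the value of
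	$t$ at a double point had no pole at $a = 0$, then its derivatives would
	have none either. We exhibit a derivative with a pole.
\end{itemize}

\section{Notation and generalities on embeddings over a ring}
\label{sec.notions}

Let $R$ be a Noetherian domain that contains $\C$. An embedding
$\A^d_R \to \A^n_R$ \emph{over $R$} is a tuple $f = (f_1, \ldots, f_n)$ that
generates $R[x] = R[x_1, \ldots, x_d]$ as an $R$-algebra. Equivalence is defined
by means of $R$-automorphisms of $\A^n_R$, and $f$ is \emph{rectifiable} if it
is equivalent to $\iota = (x_1, \ldots, x_d, 0, \ldots, 0)$. For an
$R$-automorphism $\alpha$ of $\A^d_R$ we have
$\iota \circ \alpha = (\alpha \times \id) \circ \iota$. Hence rectifiability
does not depend on the coordinates of the source. An element $t \in R[x]$ is a
\emph{coordinate} if it belongs to a set of $d$ generators of the $R$-algebra
$R[x]$.

We often write $f = (z,u)$, where $u$ is the last component and $z$ is the
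tuple of all other components.

\begin{lemma}\label{lem.shear}
Let $f = (z,u)$ be an embedding $\A^d_R \to \A^n_R$ over $R$.
\begin{enumerate}[$i)$]
	\item Let $t \in R[x]$ be a coordinate with $u - t \in R[z]$. Then $z$ is an
	embedding $\A^{d-1}_{R[t]} \to \A^{n-1}_{R[t]}$ over $R[t]$. If it is
	rectifiable, then so is $f$.
	\item If $d = 1$ and $R[z] = R[x]$, then $f$ is rectifiable.
\end{enumerate}
\end{lemma}

\begin{proof}
Subtracting a polynomial in $z$ from the last component shows that $f$ is
equivalent to $(z,t)$. This gives $i)$, because an $R[t]$-automorphism of
$\A^{n-1}_{R[t]}$ is an $R$-automorphism of $\A^n_R$ that preserves the last
coordinate. For $ii)$, take $t = x_1$ and note that an embedding of $\A^0$ is
rectified by a translation.
\end{proof}

The next proof follows Quillen \cite{Qui76}; compare also \cite{BCW77}.

\begin{proposition}\label{prop.patching}
Assume that finitely generated projective $R$-modules are free. If an embedding
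$f$ over $R$ is rectifiable over $R_\mm$ for every maximal ideal $\mm$, then it
is rectifiable over $R$.
\end{proposition}

\begin{proof}
After a translation we have $f(0) = 0$. For a variable $T$ put
$f^{T}(x) = T^{-1} f(Tx)$, which has coefficients in $R[T]$. Let $U$ be a second
variable and let $J$ be the set of all $b \in R$ such that $f^{T + bU}$ and
$f^T$ differ by an automorphism of $\A^n$ over $R[T,U]$. The substitutions
$T \mapsto T + b'U$ and $U \mapsto rU$ show that $J$ is an ideal.

Let $\mm$ be a maximal ideal. There are $s \in R \setminus \mm$ and an
automorphism $\Phi$ over $R_s$ with $f = \Phi \circ \iota$. Since $\Phi(0) = 0$,
the formula $\Phi^T(y) = T^{-1} \Phi(Ty)$ defines an automorphism over $R_s[T]$,
and $f^T = \Phi^T \circ \iota$. The automorphism
$\Phi^{T+U} \circ (\Phi^T)^{-1}$ and its inverse are congruent to the identity
modulo $U$. After replacing $U$ by $s^N U$ for large $N$, both have coefficients
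in $R[T,U]$. Thus $s^N \in J$, and we conclude that $J = R$.

Taking $b = 1$, $T = 0$ and $U = 1$, we see that $f$ is equivalent to its linear
part. The linear part is a split injection $R^d \to R^n$. Its cokernel is free
by assumption, so a linear automorphism transforms it into $\iota$.
\end{proof}

We will use Proposition~\ref{prop.patching} for a principal ideal domain and
for a polynomial ring in one variable over a discrete valuation ring. In the
second case the assumption holds by Seshadri's theorem \cite{Ses58}.

\section{Generic projection results}
\label{sec.genproj}

A statement holds for \emph{generic} complex parameters if it holds on a dense
open subset of the parameter space. If $K$ is a field that contains $\C$, then
generic points of $\C^N$ lie in any given non-empty open subset of $\A^N_K$. We
allow the empty set to have any dimension.

\subsection{Double points and the conductor}

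Let $X$ be a smooth affine scheme of pure dimension $d \geq 1$ over a field $K$
that contains $\C$. We denote by $\widetilde X$ the blow-up of $X \times X$
along the diagonal and by $E$ the exceptional divisor. A geometric point of
$\widetilde X$ is either a pair $(y,y')$ of distinct points, or a point
$y = y'$ together with a tangent line. For $b \in \OOO(X)$ put
$\delta b = b \otimes 1 - 1 \otimes b$. We regard $\delta b$ as a section of the
line bundle $\OOO(-E)$. The \emph{double point scheme}
\[
	D(z) \subseteq \widetilde X
\]
of a morphism $z = (z_1, \ldots, z_m) \colon X \to \A^m_K$ is the zero scheme of
$\delta z_1, \ldots, \delta z_m$. Its points on $E$ are the tangent lines killed
by the differential of $z$. A finite morphism $z$ is an embedding if and only
if $D(z)$ is empty.

For a finite ring extension $A \subseteq B$, the \emph{conductor} is the
annihilator of the $A$-module $B/A$. It is an ideal of $B$ that is contained in
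$A$, and its formation commutes with localization. The following fact is
familiar from multiple point theory; compare \cite{Kle81}.

\begin{lemma}\label{lem.conductor}
Let $(z,u)$ be an embedding of $X$. Assume that $z$ is finite and that its
geometric fibers have length at most two. Then the first projection
$\widetilde X \to X$ maps $D(z)$ isomorphically onto the subscheme defined by
the conductor of $K[z] \subseteq \OOO(X)$.
\end{lemma}

\begin{proof}
Put $A = K[z]$ and $B = \OOO(X) = A[u]$, and let $\cc$ be the conductor. Every
fiber of $B$ over $A$ is spanned by $1$ and $u$. Nakayama's Lemma gives
$B = A + Au$, whence $B/A \cong A/\cc$.

Let $I \subseteq B \otimes_K B$ be the ideal of the diagonal and put
$N = I/(\delta z_1, \ldots, \delta z_m)$. Then $N$ is the kernel of the
multiplication $B \otimes_A B \to B$. As a module over the first factor,
\[
	N \cong B \otimes_A (B/A) \cong B/\cc \, ,
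\]
with generator $\delta u$. Let $\mathfrak{a} \subseteq B \otimes_K B$ be the
annihilator of $N$. It follows that the first factor induces an isomorphism
$B/\cc \to (B \otimes_K B)/\mathfrak{a}$. Since the diagonal is regularly
embedded, $\widetilde X = \Proj \Sym I$. Hence
$D(z) = \Proj \Sym N = \Spec\, (B \otimes_K B)/\mathfrak{a}$.
\end{proof}

\subsection{Projections along curves}

\begin{proposition}\label{prop.curved}
Let $K = \C$ and let $(f_1, \ldots, f_m, u)$ be an embedding of $X$, where
$2m > 3d$. Fix $N \geq 2$. For generic polynomials
$\gamma_1, \ldots, \gamma_m$ of degree at most $N$, the morphism $z$ with
components $z_i = f_i + \gamma_i(u)$ has the following properties.
\begin{enumerate}[$i)$]
	\item It is finite and its fibers have length at most two.
	\item The scheme $D(z)$ is smooth of pure dimension $2d-m$, and
	$D(z) \cap E$ has dimension at most $2d-m-1$.
\end{enumerate}
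In particular, the conductor of $\C[z] \subseteq \OOO(X)$ defines a smooth
subscheme of pure dimension $2d-m$.
\end{proposition}

\begin{proof}
Choose a non-zero polynomial $Q$ with $Q(f_1, \ldots, f_m, u) = 0$. Give its
first $m$ variables weight $N$ and its last variable weight one, and let $Q^+$
be the part of highest weight. Let $c_i$ be the coefficient of degree $N$ in
$\gamma_i$. For generic $c_i$ the number $Q^+(-c_1, \ldots, -c_m, 1)$ is
non-zero. Then $Q(z - \gamma(u), u) = 0$ is an equation for $u$ over $\C[z]$
with this number as leading coefficient. Thus $z$ is finite.

The subschemes $\xi \subseteq X$ of length three form a family of dimension
$3d$. If $z$ is constant on $\xi$, then $u$ embeds $\xi$, so $1, u, u^2$ is a
basis of $\OOO(\xi)$. For a subscheme with this last property, constancy of $z$
amounts to $2m$ independent affine linear conditions on $\gamma$. As $2m > 3d$,
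we get $i)$.

The scheme $D(z)$ lies in the open subset $O \subseteq \widetilde X$ where
$\delta u \neq 0$. On $O$ the equations $\delta z_i = 0$ can be solved for the
linear coefficients of the $\gamma_i$. Hence the scheme of all pairs
$(\xi, \gamma)$ with $\xi \in D(z)$ is smooth and has codimension $m$ in the
product of $O$ with the parameter space. The same holds with $O \cap E$ in place
of $O$. Now $ii)$ follows from generic smoothness
\cite[Chp.~III, Corollary~10.7]{Har77}. The last assertion follows from
Lemma~\ref{lem.conductor}.
\end{proof}

\subsection{Linear projections over a discrete valuation ring}

\begin{proposition}\label{prop.linear}
Let $R$ be a discrete valuation ring that contains $\C$, let $f$ be an embedding
$\A^d_R \to \A^n_R$, and let $d < m < n$. For a generic complex
$m \times n$-matrix $\lambda$, the morphism $z = \lambda f$ has the following
properties.
\begin{enumerate}[$i)$]
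	\item The ring $R[x]$ is finite over $R[z]$.
	\item Over the fraction field and over the residue field of $R$, the scheme
	$D(z)$ is smooth of pure dimension $2d-m$, and $D(z) \cap E$ has dimension
	at most $2d-m-1$.
	\item If $d = 2$ and $m = n-1 \geq 4$, then over the fraction field the
	geometric fibers of $z$ have length at most two.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Y$ be the image of $f$ and let $\overline Y$ be its closure in $\PP^n_R$.
Since $\overline Y$ is flat over $R$, its special fiber has dimension $d < m$.
Hence $m$ generic linear forms have no common zero on the special fiber of
$\overline Y \setminus Y$. By properness, they have none on
$\overline Y \setminus Y$. So $\lambda$ extends to a finite morphism
$\overline Y \to \PP^m_R$ under which $Y$ is the preimage of $\A^m_R$. This
proves $i)$.

The sections $\delta f_1, \ldots, \delta f_n$ have no common zero. Thus $ii)$
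follows from Bertini's Theorem.

For $iii)$ we work over an algebraic closure of the fraction field. If
$n \geq 6$, then $D(z)$ is empty. Let $n = 5$. By $ii)$ the morphism $z$ is
immersive, so we only have to exclude fibers with three distinct points. Suppose
that they occur for generic $\lambda$. Then there is an irreducible variety of
triples of distinct points
\[
	y \, , \quad y' \, , \quad y'' = (1-s)y + sy'
\]
of $Y$ whose direction $\ell = [y' - y]$ dominates $\PP^4$. As $Y \times Y$ has
dimension four, this variety dominates $Y \times Y$. We differentiate at a
generic triple, once with $y'$ fixed and once with $y$ fixed. This shows that
$T_y Y$ and $T_{y'} Y$ both lie in $T_{y''} Y + \ell$. Hence the differential of
$(y,y') \mapsto \ell$ has rank at most two at a generic point, which contradicts
dominance.
\end{proof}

We record one consequence of Nakayama's Lemma. A finite morphism of schemes over
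a discrete valuation ring is an embedding as soon as it is one over the fraction
field and over the residue field.

\section{Families of lines and single planes}
\label{sec.lines}

\begin{lemma}\label{lem.lines}
Let $R$ be a discrete valuation ring that contains $\C$ and let $n \geq 4$. Then
every embedding $\A^1_R \to \A^n_R$ is rectifiable.
\end{lemma}

\begin{proof}
Apply a generic element of $\GL_n(\C)$ and write the embedding as $(z,u)$. By
Proposition~\ref{prop.linear}, the morphism $z$ is finite and $D(z)$ is empty
over both points of $\Spec R$. Thus $z$ is an embedding, and
Lemma~\ref{lem.shear}~$ii)$ applies.
\end{proof}

\begin{lemma}\label{lem.planes}
For $n \geq 5$, every embedding $\C^2 \to \C^n$ is rectifiable.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop.curved} we may pass to an equivalent embedding $(z,u)$
such that the conductor of $\C[z] \subseteq \C[x_1,x_2]$ is the ideal of a finite
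set $Z$. After a linear change of the source, $x_2$ is injective on $Z$. Choose
a polynomial $\phi$ such that $t = x_1 + \phi(x_2)$ agrees with $u$ on $Z$. Then
$t$ is a coordinate and $u - t \in \C[z]$. The embedding
$z \colon \A^1_{\C[t]} \to \A^{n-1}_{\C[t]}$ is rectifiable by
Lemma~\ref{lem.lines} and Proposition~\ref{prop.patching}. We conclude with
Lemma~\ref{lem.shear}~$i)$.
\end{proof}

\section{Reduction to families of planes}
\label{sec.reduction}

For an embedding $\C^3 \to \C^6$, the double point locus of a projection is a
curve $Z$, and interpolation at finitely many points no longer suffices. We
project $Z$ to a plane inside the source. This creates finitely many nodes, and
we interpolate at these by means of the first projection. The alternation is
modeled on the use of shadows in Zeeman's unknotting theorem \cite{Zee63}.

\begin{proposition}\label{prop.onecoordinate}
For $n \geq 6$, every embedding $\C^3 \to \C^n$ is equivalent to an embedding
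$(z,u)$ such that $u - t \in \C[z]$ for some coordinate $t$ of $\C^3$.
\end{proposition}

\begin{proof}
Since $2(n-1) > 9$, we may assume that the embedding $(z,u)$ has the properties
in Proposition~\ref{prop.curved}. Let $Z \subseteq \C^3$ be the smooth subscheme
defined by the conductor. Every polynomial that vanishes on $Z$ lies in
$\C[z]$. If $Z$ is finite, we find $t$ as in the proof of
Lemma~\ref{lem.planes}. So let $Z$ be a smooth curve, possibly disconnected.

The exchange of the two factors acts on $D(z) \cong Z$ as an involution
$\sigma$ with finitely many fixed points. Two distinct points of $Z$ have the
same image under $z$ if and only if $\sigma$ exchanges them. After a generic
linear change of the source, $x_3$ has finite fibers on $Z$ and
$x_3 - x_3 \circ \sigma$ has finitely many zeros on $Z$. Put
\[
	\pi = \bigl(x_1 + \beta_1(x_3), \, x_2 + \beta_2(x_3)\bigr)
\]
for generic polynomials $\beta_1$, $\beta_2$ of degree at most three. We apply
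Proposition~\ref{prop.curved} to the curve $Z \subseteq \C^3$. It shows that
$\pi|_Z$ is finite and immersive, and that the conductor of
$\C[\pi]|_Z \subseteq \OOO(Z)$ is the ideal of the finite set
\[
	\Xi = \{ \, y \in Z \mid \pi(y) = \pi(y')
	\text{ for some } y' \in Z \setminus \{y\} \, \} \, .
\]

We claim that $\Xi \cap \sigma(\Xi)$ is empty for generic $\beta$. If $y$ and
$\sigma y$ both lie in $\Xi$, then there are $y', y'' \in Z$ with
$x_3(y') \neq x_3(y)$ and $x_3(y'') \neq x_3(\sigma y)$ such that
\begin{equation}\label{eq.chain}
	\pi(y) = \pi(y') \quad \text{and} \quad \pi(\sigma y) = \pi(y'') \, .
\end{equation}
Fix such a triple $(y,y',y'')$ and view \eqref{eq.chain} as a system of affine
linear equations for $\beta$. If the sets $\{x_3(y), x_3(y')\}$ and
$\{x_3(\sigma y), x_3(y'')\}$ differ, then the system has rank four, while the
triples form a family of dimension at most three. If the two sets agree, then
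the system has rank two. In this case the triples form a family of dimension at
most one. Indeed, either $x_3(\sigma y) = x_3(y)$, so that there are finitely
many $y$ and, given $y'$, finitely many $y''$; or $x_3(\sigma y) = x_3(y')$, so
that $y$ determines $y'$ and $y''$ up to finitely many choices. In both cases
the rank exceeds the dimension, and the claim follows.

By the claim, $z$ is injective on $\Xi$. Hence some $\psi \in \C[z]$ agrees with
$u - x_3$ on $\Xi$. The restriction of $u - x_3 - \psi$ to $Z$ vanishes on $\Xi$,
so it equals $\phi(\pi)|_Z$ for a polynomial $\phi$. Now
$u - x_3 - \psi - \phi(\pi)$ vanishes on $Z$ and thus lies in $\C[z]$. The
polynomial $t = x_3 + \phi(\pi)$ forms a coordinate system together with the two
components of $\pi$, and $u - t \in \C[z]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}, assuming Theorem~\ref{thm.family}]
Take $(z,u)$ and $t$ as in Proposition~\ref{prop.onecoordinate}. Then $z$ is an
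embedding $\A^2_{\C[t]} \to \A^{n-1}_{\C[t]}$ with $n - 1 \geq 5$. It is
rectifiable by Theorem~\ref{thm.family}, and Lemma~\ref{lem.shear}~$i)$ finishes
the proof.
\end{proof}

\section{Families of planes}
\label{sec.families}

In this section we prove Theorem~\ref{thm.family}. By
Proposition~\ref{prop.patching} and a translation of the parameter, it is enough
to establish the following local statement.

\begin{proposition}\label{prop.local}
Let $R = \C[a]_{(a)}$ and let $n \geq 5$. Then every embedding
$f \colon \A^2_R \to \A^n_R$ is rectifiable.
\end{proposition}

\subsection{Notation and normalizations}

We put $K = \C(a)$ and $B = R[x_1,x_2]$. Let
\[
	L = \bigcup_{j \geq 1} \C((a^{1/j}))
\]
be the field of Puiseux series. It is algebraically closed and contains $K$. We
fix an $a$-adic absolute value on $L$, so that $|a| < 1$ and
$R = \{ \, b \in K \mid |b| \leq 1 \, \}$.

By Lemma~\ref{lem.planes} we may apply an automorphism with complex coefficients
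and assume that $f \equiv \iota$ modulo $a$. Next we apply a generic element of
$\GL_n(\C)$ and write
\[
	f = (p,v,u) \, , \qquad z = (p,v) \, ,
\]
where $p$ has $n - 2 \geq 3$ components. Modulo $a$, the morphism $p$ is an
injective linear map. By Proposition~\ref{prop.linear}, the ring $B$ is finite
over $R[p]$, and over $K$ we have
\begin{equation}\label{eq.dimensions}
	\dim D(p) \leq 1 \quad \text{and} \quad \dim (D(p) \cap E) \leq 0 \, .
\end{equation}
From now on, all double point schemes are taken over $K$.

Multiplication by $a$ is surjective on the finite $R[p]$-module $B/R[p]$. By
Nakayama's Lemma there is $e \in R[p]$ such that
\[
	w = 1 - ae \quad \text{satisfies} \quad wB \subseteq R[p] \, .
\]
Let $W \subseteq L^2$ be the zero set of $w$. Since $B_w = R[p]_w$, every
$L$-point of $D(p)$ lies over $W \times W$. As $e$ has coefficients in $R$, we
have
\begin{equation}\label{eq.outside}
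	\max(|x_1(y)|, |x_2(y)|) > 1 \quad \text{for all } y \in W \, .
\end{equation}

Let $\cc$ be the conductor of $R[z] \subseteq B$. It contains $w$, so $a$ is
invertible in $B/\cc$. By Proposition~\ref{prop.linear} and
Lemma~\ref{lem.conductor}, $Z = \Spec B/\cc$ is a finite reduced $K$-scheme.
Moreover, $Z(L) \subseteq W$. After a generic linear change of $x_1$, $x_2$ with
complex coefficients, we may therefore assume the following.
\begin{enumerate}[(A)]
	\item The function $x_2$ is injective on $Z(L)$, and $|x_2| > 1$ on $Z(L)$.
	\item Up to a factor in $K^\ast$, the polynomial $w$ is monic in $x_1$.
\end{enumerate}

\subsection{Choosing a coordinate}

Consider
\[
	g = \prod_{y \in Z(L)} \left( 1 - \frac{x_2}{x_2(y)} \right) \in K[x_2] \, .
\]
By (A) we can write $g = 1 - aq$ with $q \in R[x_2]$, and the natural map
\[
	R[x_2]/(g) = K[x_2]/(g) \longrightarrow B/\cc
\]
is an isomorphism. In particular, $g \in \cc$ and there is $\phi \in R[x_2]$
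with $u - x_1 - \phi \in \cc$. Both $q$ and $e$ are inverse to $a$ in $B/\cc$.
Hence $q - e \in \cc$, and so $q \in R[z]$. For a positive integer $N$ put
\[
	s = x_1 + \phi + q^N \quad \text{and} \quad \theta = x_2 \, g \, .
\]
Then $u - s$, $g$ and $\theta$ all lie in $R[z]$.

\begin{lemma}\label{lem.outside}
If $N$ is large, then $\max(|s(y)|, |\theta(y)|) > 1$ for all $y \in W$.
\end{lemma}

\begin{proof}
Let $y \in W$ with $|\theta(y)| \leq 1$. If $|x_2(y)| \leq 1$, then
$|s(y)| = |x_1(y)| > 1$ by \eqref{eq.outside}. Otherwise $|g(y)| < 1$, which
forces $g$ to be non-constant and gives $|q(y)| = |a|^{-1}$. On the subset of
$W$ where $|g| < 1$, the function $|x_2|$ is bounded. By (B), the function
$|x_1 + \phi|$ is bounded there as well, say by $C \geq 1$. If
$|a|^{-N} > C$, then $|s(y)| = |a|^{-N} > 1$.
\end{proof}

We fix such an $N$. Choose a countable subfield $k_0 \subseteq \C$ such that
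$p$, $s$ and $g$ have coefficients in $K_0 = k_0(a)$. Let
$h_0, h_1, h_2 \in \C$ be algebraically independent over $k_0$, and define
\begin{equation}\label{eq.t}
	t = s + h_0 \, g + h_1 \, \theta + h_2 \, \theta^2 \, .
\end{equation}
Since $t - x_1 \in R[x_2]$, we have $B = R[t,x_2]$. Moreover, $u - t \in R[z]$.

\subsection{Moving the double points away}

The next lemma is the key step in the proof of Theorem~\ref{thm.family}.

\begin{lemma}\label{lem.key}
Let $(y,y') \in W \times W$ be the image of an $L$-point of $D(p)$. If
$t(y) = t(y')$, then $|t(y)| > 1$.
\end{lemma}

\begin{proof}
Put $c = t(y) = t(y')$ and suppose that $|c| \leq 1$. First we show that
\begin{equation}\label{eq.theta}
	|\theta(y)| > 1 \quad \text{and} \quad |\theta(y')| > 1 \, .
\end{equation}
If $|\theta(y)| \leq 1$, then $|g(y)| \leq 1$. This follows from $g \in R[x_2]$
if $|x_2(y)| \leq 1$, and from $\theta = x_2 g$ otherwise. Now \eqref{eq.t} gives
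$|s(y)| \leq 1$, contrary to Lemma~\ref{lem.outside}. The same applies to $y'$.

Choose $k_0$-derivations $\partial_0, \partial_1, \partial_2$ of the field $\C$
with $\partial_i h_i = 1$ and $\partial_i h_j = 0$ for $i \neq j$. We let them act
on the coefficients of Puiseux series. In this way we get $K_0$-derivations of
$L$ that satisfy
\begin{equation}\label{eq.bounded}
	|\partial_i b| \leq |b| \quad \text{for all } b \in L \, .
\end{equation}
For $\lambda_0, \lambda_1, \lambda_2 \in L$ consider
\[
	\partial = \lambda_0 \partial_0 + \lambda_1 \partial_1 + \lambda_2 \partial_2
	\quad \text{and} \quad
	r = \lambda_0 \, g + \lambda_1 \, \theta + \lambda_2 \, \theta^2 \, .
\]
Applying $\partial$ to the coefficients of the polynomial $t$ yields $r$. Let
$dt$ be the differential of $t$ with respect to $x_1$ and $x_2$, and let
$\partial$ act on $y, y' \in L^2$ entry by entry. The chain rule gives
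\begin{equation}\label{eq.chainrule}
	\partial c = r(y) + dt_y(\partial y) = r(y') + dt_{y'}(\partial y') \, .
\end{equation}

Let $F \subseteq L$ be the field generated over $K_0$ by the entries of $y$ and
$y'$, and put $V = \Der_{K_0}(F,L)$. The dimension of $V$ over $L$ is the
transcendence degree of $F$ over $K_0$. Since $D(p)$ is defined over $K_0$, it
follows from \eqref{eq.dimensions} that $\dim V \leq 1$, and that $V = 0$ if
$y = y'$. Define a linear form on $V$ by
\[
	\omega(\eta) = dt_y(\eta y) - dt_{y'}(\eta y') \, .
\]
By \eqref{eq.chainrule} we have
\begin{equation}\label{eq.omega}
	\omega(\partial|_F) = r(y') - r(y) \, .
\end{equation}

We claim that $\omega$ is injective. Otherwise $y \neq y'$ and $\omega = 0$. Then
\eqref{eq.omega}, applied to $\partial_0$ and to $\partial_1$, gives
$g(y) = g(y')$ and $\theta(y) = \theta(y')$. These values are non-zero by
\eqref{eq.theta}, so $x_2(y) = x_2(y')$. As $t(y) = t(y')$ and $B = R[t,x_2]$, we
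get $y = y'$. This contradiction proves the claim.

Let $\rho$ be an element of $\{\theta(y), \theta(y')\}$ with minimal absolute
value, and take
\[
	\lambda_0 = 0 \, , \qquad
	\lambda_1 = \frac{\rho}{\theta(y)} + \frac{\rho}{\theta(y')} \, , \qquad
	\lambda_2 = - \frac{\rho}{\theta(y) \, \theta(y')} \, .
\]
Then $r(y) = r(y') = \rho$. By \eqref{eq.omega} and the claim, $\partial$
vanishes on $F$. So \eqref{eq.chainrule} becomes $\partial c = \rho$, and
$|\partial c| > 1$ by \eqref{eq.theta}. On the other hand, \eqref{eq.theta} shows
that $|\lambda_i| \leq 1$ for all $i$. Hence \eqref{eq.bounded} gives
$|\partial c| \leq |c| \leq 1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.local}]
Put $S = R[t]$, so that $B = S[x_2]$. By Lemma~\ref{lem.shear}~$i)$ it is enough
to rectify the embedding
\[
	z = (p,v) \colon \A^1_S \longrightarrow \A^{n-1}_S \, .
\]

Consider the double point scheme $D(p,t) \subseteq D(p)$ of the morphism
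$(p,t) \colon \A^2_K \to \A^{n-1}_K$. Its image under $(y,y') \mapsto t(y)$ is a
constructible subset of $\A^1_K$. Let $\Sigma$ be the set of $L$-points of this
subset. By Lemma~\ref{lem.key}, all $c \in \Sigma$ satisfy $|c| > 1$. Thus
$\Sigma$ is not cofinite in $L$, so it is finite, and
\[
	\mu = \prod_{c \in \Sigma} \left( 1 - \frac{t}{c} \right)
	\quad \text{lies in} \quad 1 + aS \, .
\]
The extension $S_\mu[p] \subseteq B_\mu$ is finite. The corresponding morphism is
an embedding modulo $a$, because $p$ is one. It is also an embedding over $K$,
because inverting $\mu$ removes all of $D(p,t)$. Hence $S_\mu[p] = B_\mu$. By
Lemma~\ref{lem.shear}~$ii)$, the embedding $z$ is rectifiable over $S_\mu$.

Now let $\mm$ be a maximal ideal of $S$ that contains $\mu$. Then
$a \notin \mm$, so $S_\mm$ is the localization of $K[t]$ at a non-zero prime
ideal. This is a discrete valuation ring. Since $n - 1 \geq 4$,
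Lemma~\ref{lem.lines} shows that $z$ is rectifiable over $S_\mm$.

Thus $z$ is rectifiable at every maximal ideal of $S$. By
Proposition~\ref{prop.patching} it is rectifiable over $S$.
\end{proof}

This completes the proofs of Theorem~\ref{thm.family} and
Theorem~\ref{thm.main}.

\begin{remark}
Although the proof uses transcendental complex numbers, both theorems hold over
every algebraically closed field of characteristic zero. Indeed, a given
embedding is defined over a countable algebraically closed subfield, which
embeds into $\C$. The existence of a rectifying automorphism and its inverse,
with given degrees, is the solvability of a finite system of polynomial
equations over this subfield. By Hilbert's Nullstellensatz, solvability descends
from $\C$.
\end{remark}

\end{document}
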